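\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\SAut}{\mathrm{SAut}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Hol}{\mathrm{Hol}}
\newcommand{\Z}{\mathbf Z}
\title{Mapping Cubulated Hyperbolic Groups\\ Onto Automorphism Groups Of Free Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A group is {\em cubulated\/} if it acts properly and cocompactly on a CAT(0) cube complex.

We prove that a non-elementary cubulated hyperbolic group without non-trivial finite normal subgroups maps onto the special automorphism group $\SAut(F_n)$ of a free group, for every sufficiently large $n$. In particular $\SAut(F_n)$ is a Hurwitz group for large $n$.

Un groupe est {\em cubul\'e\/} s'il agit proprement et cocompactement sur un complexe cubique CAT(0).

Nous montrons qu'un groupe hyperbolique cubul\'e non \'el\'ementaire, sans sous-groupe fini distingu\'e non trivial, se surjecte sur $\SAut(F_n)$ pour tout $n$ assez grand.
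\end{abstract}

\section*{Introduction}

{\bf Definition 0.1.} The {\em special automorphism group\/} $\SAut(F_n)$ of the free group $F_n$ consists of the automorphisms acting on $\Z^n$ with determinant $1$. A group is {\em $(p,q,r)$-generated\/} if it is generated by two elements of orders $p$ and $q$ whose product has order $r$. A $(2,3,7)$-generated group is called a {\em Hurwitz group}.

Higman conjectured that a finitely generated non-elementary Fuchsian group maps onto almost all alternating groups. We settle the corresponding problem for the groups $\SAut(F_n)$. The solution applies to a much wider class of groups, which includes the fundamental groups of closed hyperbolic $3$-manifolds.

The closest earlier results are the following.

M.~Conder \cite{C} showed that large alternating groups are Hurwitz groups. B.~Everitt \cite{E} proved Higman's conjecture, and M.~Liebeck and A.~Shalev \cite{LS} gave a second proof.

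A.~Lucchini, M.C.~Tamburini and J.S.~Wilson \cite{LTW} proved that $\mathrm{SL}_n(\Z)$ is a Hurwitz group for $n\geq 287$.

M.C.~Tamburini and J.S.~Wilson \cite{TW} generated $\mathrm{Aut}(F_n)$, $n\geq 18$, by two elements of orders $2$ and $3$. J.~Lanier \cite{L} generated $\SAut(F_n)$ by seven elements of any given order $k\geq 6$, and by eight elements of order $5$, for large $n$. We reduce these numbers to two, and we prescribe the order of the product as well.

Our homomorphisms are obtained by labelling hyperplanes with group elements which commute whenever the hyperplanes cross. This device is due to J.~Crisp and B.~Wiest \cite{CW} and to F.~Haglund and D.~Wise \cite{HW}. It replaces the joining of coset diagrams used in \cite{C,E,LTW}. As in those papers, all large $n$ are reached by combining pieces of coprime sizes. Here such pieces are not available at the outset, and we produce them by applying the same construction a first time to alternating groups.

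Section 1 states the results.

Section 2 constructs a cocycle with small support and collects the facts about quasiconvex subgroups that we use.

Section 3 proves the main theorem.

\section{Main results}

{\bf Definition 1.1.} A hyperbolic group is {\em cubulated\/} if it acts properly and cocompactly on a CAT(0) cube complex. It is {\em non-elementary\/} if it is not virtually cyclic.

Free products of two finite groups are cubulated, since they act on trees. So are hyperbolic triangle groups \cite{NR} and fundamental groups of closed hyperbolic $3$-manifolds \cite{BW}.

{\bf Theorem 1.1.} {\sl Let $\Gamma$ be a non-elementary cubulated hyperbolic group without non-trivial finite normal subgroups. There is an integer $n_0$ such that, for every $n\geq n_0$, there is an epimorphism
$$\Gamma\longrightarrow \SAut(F_n)$$
with torsion-free kernel.}

Write $\mathrm{SOut}(F_n)$ for the image of $\SAut(F_n)$ in $\mathrm{Out}(F_n)$.

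{\bf Corollary 1.1.} {\sl Let $M_n$ be $\SAut(F_n)$, $\mathrm{SOut}(F_n)$ or $\mathrm{SL}_n(\Z)$, and let $p,q,r\geq2$.

(i) $M_n$ is $(p,q,r)$-generated for all large $n$ if and only if $1/p+1/q+1/r<1$. In particular $M_n$ is a Hurwitz group for all large $n$.

(ii) If $(p,q)\neq(2,2)$, then $M_n$ is generated by two elements of orders $p$ and $q$ for all large $n$.

(iii) The fundamental group of a closed hyperbolic $3$-manifold maps onto $M_n$ for all large $n$.}

This follows by applying Theorem 1.1 to the examples above. Orders are preserved in the two quotients because the kernel of $\SAut(F_n)\to\mathrm{SL}_n(\Z)$ is torsion-free \cite{BT}. The condition in (i) is necessary because the other triangle groups are virtually abelian.

{\bf Remark.} One cannot replace $\SAut(F_n)$ by $\mathrm{Aut}(F_n)$ in Theorem 1.1, since $\Gamma$ may be perfect. We give no explicit value of $n_0$.

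\section{Thin sets and walls}

Fix $\Gamma$ as in Theorem 1.1, acting on a cube complex $X$. After a cubical subdivision no element exchanges the two sides of a hyperplane. Every element then either fixes a vertex or translates a combinatorial geodesic line \cite{H}.

{\bf Definition 2.1.} A subset of an infinite hyperbolic group is {\em thin\/} if it is a finite union of products
$$g_0H_1g_1\cdots H_sg_s\qquad(s\geq 0),$$
where the $g_i$ are elements and the $H_i$ are quasiconvex subgroups of infinite index. A subcomplex of $X$ is {\em thin\/} if it is a finite union of sets $\Theta C$, with $\Theta\subset\Gamma$ thin and $C$ a finite subcomplex.

Products, inverses and finite unions of thin sets are thin. If $Y,Y'$ are thin subcomplexes, then $\{\gamma:\gamma Y\cap Y'\neq\emptyset\}$ is thin, since the action is proper.

Every thin subcomplex lies in a connected thin subcomplex. Indeed, enlarge $C$ to a finite connected subcomplex which meets its translates by the $g_i$ and by generators of the $H_i$. Then add the sets $\Theta'C$ for all initial subproducts $\Theta'$, and connect the finitely many pieces by paths.

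We use the following known facts.

\begin{itemize}
\item[(F1)] In a hyperbolic group, centralizers of elements and intersections of two quasiconvex subgroups are quasiconvex. There are finitely many conjugacy classes of torsion elements \cite[Chapter III.$\Gamma$]{BH}.
\item[(F2)] If $P$ is quasiconvex, the elements $\gamma$ for which $P\cap\gamma P\gamma^{-1}$ is infinite form finitely many double cosets $P\gamma P$ \cite{GMRS}.
\item[(F3)] An infinite hyperbolic group is not a thin subset of itself \cite{M1}.
\item[(F4)] Thin subsets of $\Gamma$ are closed in the profinite topology. Indeed, quasiconvex subgroups of $\Gamma$ are separable \cite{A,HW}, and in a hyperbolic group with this property every product of quasiconvex subgroups is separable \cite{M2}.
\end{itemize}

A {\em cocycle\/} is a function from oriented edges of $X$ to $\Z$ which changes sign under reversal and sums to zero around each square.

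{\bf Proposition 2.1.} {\sl There exist a non-elementary quasiconvex subgroup $P$ of infinite index in $\Gamma$, a connected subcomplex $Z$ on which $P$ acts cocompactly, and a $P$-invariant cocycle $\omega$, such that:

(i) $Z$ contains the support of $\omega$ and every square having an edge in this support;

(ii) some $f\in P$ translates a line $\ell\subset Z$, and $\omega$ sums to $\pm1$ along one period of $\ell$.}

Proof. Choose a free quasiconvex subgroup $F$ of rank $2$ and infinite index. Choose $f\in F\setminus\{1\}$ with axis $\ell$, and a hyperplane $W$ crossing $\ell$. It crosses $\ell$ exactly once, so no non-trivial power of $f$ preserves it. Hence the stabilizer $P_0$ of $W$, which is quasiconvex, has infinite index. Let $Y_F\supset\ell$ be a connected subgraph on which $F$ acts cocompactly.

There is a finite set $D$ with three properties:
\begin{itemize}
\item if $\gamma W$ equals or crosses $W$, then $\gamma\in P_0DP_0$;
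\item if $\gamma W$ crosses $Y_F$, then $\gamma\in FDP_0$;
\item if $\gamma W$ crosses a fixed period of $\ell$, then $\gamma\in DP_0$.
\end{itemize}
By (F3), choose $\gamma_0$ outside $\Theta=\langle f\rangle P_0DP_0\cup FDP_0$. By (F4), choose a normal subgroup $K$ of finite index such that $\gamma_0\notin\Theta K$, and such that $d\notin\langle f\rangle P_0K$ for every $d\in D\setminus\langle f\rangle P_0$. Put $K_1=\langle f\rangle K$.

No hyperplane of $\mathcal U=K_1\gamma_0W$ crosses $Y_F$, and none equals or crosses a hyperplane of $K_1W$. Let $Z$ be the convex subcomplex spanned by the vertices which no member of $\mathcal U$ separates from $Y_F$. Let $P$ be its stabilizer in $K_1$.

The group $K_1$ permutes the regions cut out by $\mathcal U$. Hence $P$ acts cocompactly on $Z$ and is quasiconvex. It contains $F\cap K_1$, so it contains $f$ and is non-elementary.

The complex $Z$ lies on one side of $\gamma_0W$. The line $\gamma_0\ell$ goes arbitrarily far from $\gamma_0W$ on the other side, since otherwise a power of $f$ would preserve $W$. So $P$ has infinite index.

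Co-orient $W$, and transport this co-orientation by $K_1$. Let $\omega$ count, with signs, the crossings with those hyperplanes of $K_1W$ which cross $Z$. Their carriers lie in $Z$, which gives (i). By the choice of $K$, the only hyperplanes of $K_1W$ crossing the fixed period of $\ell$ are of the form $f^jW$. Exactly one of these does so, which gives (ii). \hfill QED

\medskip
We fix $P,Z,\omega,f,\ell$ and a vertex $x_0\in Z$. Put
$$P^+=\{\gamma\in\Gamma:\ P\cap\gamma P\gamma^{-1}\text{ has finite index in }P\}.$$

{\bf Lemma 2.1.} {\sl (i) $P^+$ is a group containing $P$ with finite index.

(ii) The set $N=\{u\in\Gamma: P^+\cap uP^+u^{-1}\neq1\}$ is contained in a thin set.

(iii) There is $b\in P$ such that, for $\gamma\notin P^+$, the complex $\gamma Z$ meets at most one of the lines $\ell_0=\ell$ and $\ell_1=b\ell$.}

Proof. (i) The set $P^+$ is closed under multiplication. By (F2) it is a finite union of double cosets $P\gamma P$, and each of these contains finitely many cosets $\gamma'P$. Left multiplication by an element of $P^+$ is an injection of the finite set $P^+/P$ into itself, hence a bijection. So $P^+$ is a group. In particular it is quasiconvex and of infinite index.

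(ii) The elements $u$ giving an infinite intersection form a thin set, by (F2). Otherwise $u$ conjugates a non-trivial torsion element of $P^+$ into $P^+$. By (F1), such $u$ lie in finitely many sets $P^+C(t)dP^+$, where $C(t)$ is the centralizer of a torsion element $t\neq1$. This centralizer has infinite index. If it did not, the finitely many conjugates of $t$ would generate a finite normal subgroup, by Dietzmann's lemma.

(iii) The elements $\gamma\notin P^+$ such that $\gamma Z$ meets $\ell$ form a set $\langle f\rangle DP$, with $D$ finite and disjoint from $P^+$. We need $b\in P$ outside the sets
$$\langle f\rangle\,(P\cap dPd'^{-1})\,\langle f\rangle\qquad(d,d'\in D).$$
Now $P\cap dPd'^{-1}$ is empty or a coset of $P\cap dPd^{-1}$, which has infinite index in $P$. These sets are therefore thin in $P$, and (F3) applied to $P$ gives $b$. \hfill QED

\medskip
Put $f_0=f$ and $f_1=bfb^{-1}$, so that $f_s$ translates $\ell_s$.

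{\bf Definition 2.2.} A {\em test set\/} is a thin set $Q\subset\Gamma$ with $QP=Q$ and $1\notin Q$. An epimorphism $\theta$ from $\Gamma$ onto a finite group $G$ {\em passes\/} $Q$ if $1\notin\theta(Q)$ and $\theta(P)$ contains no non-trivial normal subgroup of $G$.

Finite unions of test sets are test sets. Every test set $Q$ is passed by some $\theta$. Indeed, (F4) gives a normal subgroup $K$ of finite index disjoint from $Q$. Then $PK$ is also disjoint from $Q$, and the action of $\Gamma$ on $\Gamma/PK$ passes $Q$.

For a finite set $S$ of letters, let $M(S)$ denote either $\Alt(S)$ or the special automorphism group of the free group on $S$. We use the same choice for all $S$. In both cases $\Alt(S)\subset M(S)$, and $M(S)\subset M(S')$ for $S\subset S'$. Groups attached to disjoint sets commute.

{\bf Lemma 2.2.} {\sl Let $|S|,|S'|\geq5$.

(i) $M(S)$ is perfect, and it is the normal closure of any non-trivial element of $\Alt(S)$.

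(ii) If $S\cap S'\neq\emptyset$, then $M(S)$ and $M(S')$ generate $M(S\cup S')$.

(iii) Let $p_1,p_2,p_3\geq11$ be distinct primes, with maximum $p$. If $|S|$ is large enough, $M(S)$ is generated by elements $x_1,x_2,x_3$ of orders $p_1,p_2,p_3$, each conjugate in $M(S)$ to an even permutation. If $M=\Alt$, each $x_i$ can be chosen to move at least $|S|/p$ letters.}

Proof. Parts (i) and (ii) are standard for alternating groups. The special automorphism group is generated by the transvections $r_{ab}:a\mapsto ab$ and $l_{ab}:a\mapsto ba$ \cite{G}. Those of each kind are conjugate under $\Alt(S)$. For distinct $a,b,c$, the transvection $r_{ac}$ is a commutator of $r_{ab}^{\pm1}$ and $r_{bc}^{\pm1}$, and similarly for $l_{ac}$. This gives (i) and (ii) in the second case.

For (iii), Everitt's theorem \cite{E} applied to $\Z/p_1*\Z/p_2$ gives generators $x_1,x_2$ of $\Alt(S)$. Every orbit of $x_2$ contains a letter moved by $x_1$, and conversely. So both move at least $|S|/p$ letters. If $M=\Alt$, let $x_3$ be a product of as many disjoint $p_3$-cycles as possible.

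Otherwise take a $p_3$-cycle $\tau$, and letters $a,b,c,d$ which together with their images under $\tau$ are eight distinct letters. Put $t=r_{ab}l_{cd}$ and $x_3=t\tau t^{-1}$. Then $u=x_3\tau^{-1}$ is a product of four transvections or their inverses on disjoint pairs of letters, among them $r_{ab}$ and $l_{cd}$.

Conjugate $u$ by an even permutation to an element $v$ which has a factor $r_{be}$ and shares only the letter $b$ with $u$. A suitable commutator of $u^{\pm1}$ and $v^{\pm1}$ is $r_{ae}$. A left transvection is obtained in the same way. Hence $x_1,x_2,x_3$ generate $M(S)$. \hfill QED

\section{Proof of Theorem 1.1}

We first make some choices inside $\Gamma$. They depend on a connected thin subcomplex $Y_0\supset Z$, and we call them a {\em frame\/} for $Y_0$.

Let $E=\{\gamma:\gamma Z\cap Y_0\neq\emptyset\}$. Put $h_1=1$, and let $\sigma_1$ be the constant path at $x_0$. By (F3) and Lemma 2.1 (ii), we can choose successively $h_2,h_3\in\Gamma$, with shortest edge paths $\sigma_j$ from $x_0$ to $h_jZ$, such that
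$$h_i^{-1}h_j\notin E^{-1}E\cup N\quad\text{and}\quad h_jZ\cap\sigma_i=\emptyset\qquad(i<j).$$
Put
$$Y=Y_0\cup\bigcup_{i=1}^3(\sigma_i\cup h_iZ),\qquad B=\{\gamma:\gamma Y\cap Y\neq\emptyset\},\qquad A=PBBP.$$
The complex $Y$ is connected and thin. The sets $B\subset A$ are thin and symmetric, and they contain $P$.

Choose generators $\gamma_1,\dots,\gamma_q$ of $\Gamma$ outside $A$. To do so, take any finite generating set, and use (F3) to find $\gamma\notin A$ with $\gamma s\notin A$ for each generator $s$.

Finally let $Q$ be the union of the following sets:
\begin{itemize}
\item[(Q1)] $\{\gamma\notin P:\gamma Z\cap Z\neq\emptyset\}$;
\item[(Q2)] $h_j^{-1}h_iE^{-1}E$, for $i\neq j$;
\item[(Q3)] $h_j^{-1}\{\gamma:\gamma Z\text{ contains an edge of }\sigma_i\}$, for $i\leq j$;
\item[(Q4)] $E_0^{-1}E_1$, where $E_s=\{\gamma\notin P^+:\gamma Z\cap\ell_s\neq\emptyset\}$;
\item[(Q5)] $u^{-1}Pc^{-1}uc'P$, for $u=h_i^{-1}h_j$ with $i\neq j$, and $c,c'\in P^+$ not both in $P$;
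\item[(Q6)] $\gamma_j^{-1}A$, for $1\leq j\leq q$.
\end{itemize}
These are finitely many test sets. The set (Q4) avoids $1$ by Lemma 2.1 (iii), and (Q5) avoids $1$ because $u\notin N$. For the others this holds by construction.

Let $\theta:\Gamma\to G$ pass $Q$. We write $\bar\gamma$ for $\theta(\gamma)$, and $K$ for the kernel.

{\bf Definition 3.1.} An {\em alphabet\/} is a finite $G$-set $I$ on which $G$ acts by even permutations, of the following form. It is the disjoint union of the {\em layers\/} $G\times\{l\}$, for $1\leq l\leq m$ with $m\geq 2q+3$, and of possibly some further orbits. Each further orbit has a marked point whose stabilizer meets $\theta(A)$ only in $1$.

The {\em block\/} $S\subset I$ consists of the letters $(1,l)$ for $l\leq m$, the letters $(\bar\gamma_j,2j-1)$ and $(\bar\gamma_j,2j)$ for $j\leq q$, and the marked points.

We view $G$ as a subgroup of $M(I)$. By (Q6) and the condition on the marked points,
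\begin{equation}\label{disj}
aS\cap S=\emptyset\qquad\text{for all }a\in\theta(A)\setminus\{1\}.
\end{equation}

{\bf Proposition 3.1.} {\sl Let $x_1,x_2,x_3$ generate $M(S)$ as in Lemma 2.2 (iii), with all $p_i>|G|$. There is an epimorphism $\rho:\Gamma\to M(I)$ with the following properties.

(i) If $\delta$ has finite order, then $\rho(\delta)$ is conjugate to $\bar\delta$.

(ii) If $\delta x_0\in Y_0$, then $\rho(\delta)=\big(\prod_{g\in\theta(B)}gy_gg^{-1}\big)\bar\delta$, where each $y_g$ is a power of one of $x_1,x_2,x_3$.}

The blocks $gS$ with $g\in\theta(B)$ are pairwise disjoint by (\ref{disj}), so the factors of the product in (ii) commute.

Proof. For $g\in G$, let $\omega_g$ be the sum of the cocycles $\gamma\omega$ over all cosets $\gamma P$ with $\bar\gamma\in g\theta(P)$. This sum is locally finite. It depends only on $g\theta(P)$, and $\delta\omega_g=\omega_{\bar\delta g}$ for $\delta\in\Gamma$.

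The support of $\omega_{g\bar h_i}$ lies in the union of the complexes $\gamma h_iZ$ with $\bar\gamma=g$. Put
$$G_0=\bigcap_{i=1}^3\bar h_i\,\theta(P)\,\bar h_i^{-1}\ \subset\ \theta(B).$$
The test sets give four properties.

\begin{itemize}
\item[(a)] For given $g$, at most one of the three cocycles $\omega_{g\bar h_i}$ is non-zero on a given translate of $Y_0$. Otherwise $\bar h_i^{-1}\bar h_j\in\theta(E^{-1}E)$ for some $i\neq j$, contrary to (Q2).
\item[(b)] On $h_iZ$ we have $\omega_{\bar h_i}=h_i\omega$, by (Q1).
\item[(c)] The cocycle $\omega_{\bar h_j}$ vanishes on $\sigma_i$ for $i\leq j$, by (Q3).
\item[(d)] If $g\notin G_0$, there are $i$ and $s$ such that $\omega_{g\bar h_i}$ vanishes on $h_i\ell_s$.
\end{itemize}

To prove (d), suppose first that $g\bar h_i\in\bar h_i\bar c_i\theta(P)$ with $c_i\in P^+$, for all $i$. For $u=h_i^{-1}h_j$ this gives $\bar u\in\theta(Pc_i^{-1}uc_jP)$. By (Q5) all the $c_i$ then lie in $P$, and $g\in G_0$.

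So $\bar h_i^{-1}g\bar h_i\notin\theta(P^+)$ for some $i$. If $\omega_{g\bar h_i}$ were non-zero on both $h_i\ell_0$ and $h_i\ell_1$, the coset $\bar h_i^{-1}g\bar h_i\theta(P)$ would meet both $\theta(E_0)$ and $\theta(E_1)$. This is excluded by (Q4).

\medskip
{\em First step: the homomorphism.} For an oriented edge $e$ put
$$\eta_g(e)=\prod_{i=1}^3\big(gx_ig^{-1}\big)^{\omega_{g\bar h_i}(e)}\in M(gS),\qquad \Omega(e)=\prod_{g\in G}\eta_g(e).$$

Let $C$ be an edge or a square on which $\eta_g$ is not identically $1$. By Proposition 2.1 (i), $C$ lies in some $\gamma h_iZ\subset\gamma Y$ with $\bar\gamma=g$. By (a), only one index $i$ contributes to $\eta_g$ on $C$. If $\eta_{g'}$ with $g'\neq g$ is also non-trivial on $C$, then $g^{-1}g'\in\theta(B)$, so $gS$ and $g'S$ are disjoint.

Thus all factors occurring on $C$ commute. The products above are well defined, and both $\eta_g$ and $\Omega$ multiply to $1$ around every square.

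As $X$ is simply connected, the product of $\Omega$ along a path from $v$ to $v'$ depends only on the endpoints. We denote it by $\Omega(v,v')$, and define $\eta_g(v,v')$ similarly. We have $\Omega(\delta v,\delta v')=\bar\delta\,\Omega(v,v')\,\bar\delta^{-1}$. Therefore
$$\rho(\delta)=\Omega(x_0,\delta x_0)\,\bar\delta$$
is a homomorphism. Likewise $k\mapsto\eta_g(x_0,kx_0)$ is a homomorphism $K\to M(gS)$, which we also call $\eta_g$.

If $\delta$ has finite order, it fixes a vertex $v$. Then $\rho(\delta)=\Omega(x_0,v)\,\bar\delta\,\Omega(x_0,v)^{-1}$, which proves (i).

On the edges of $KY$, only the $\eta_g$ with $g\in\theta(B)$ can be non-trivial, and they take values in commuting groups. Hence
\begin{equation}\label{prod}
\Omega(v,v')=\prod_{g\in\theta(B)}\eta_g(v,v')\qquad\text{if $v,v'$ are joined by a path in }KY.
\end{equation}
Applying this to a path in $Y_0$ and using (a) proves (ii).

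\medskip
{\em Second step: a diagonal copy of $M(S)$.} For $g\in G$ and a subgroup $T\leq gG_0g^{-1}$, the sets $tgS$ with $t\in T$ are disjoint by (\ref{disj}). Put
$$\Delta(T,g)=\Big\{\prod_{t\in T}txt^{-1}\ :\ x\in M(gS)\Big\},\qquad\Delta=\Delta(G_0,1).$$
We show that $\Delta\subset\rho(K)$.

Let $J\leq K$ be generated by the six elements $k_{is}=h_if_s^{|G|}h_i^{-1}$. Let $\sigma$ be the path which follows $\sigma_i$ and then runs inside $h_iZ$ to the line $h_i\ell_s$. We can go from $x_0$ to $k_{is}x_0$ along $\sigma$, then along $|G|$ periods of this line, then back along $k_{is}\sigma$. This path lies in $KY$. By (\ref{prod}),
$$\rho(k)=\prod_{g\in\theta(B)}\eta_g(k)\qquad\text{for all }k\in J.$$

By (a), (b) and (c),
$$\eta_1(k_{is})=w_i\,x_i^{\pm|G|}\,w_i^{-1}\qquad\text{with }w_i\in\langle x_j:j<i\rangle.$$
As $p_i>|G|$, induction on $i$ shows that $\eta_1(J)$ contains every $x_i$. So $\eta_1(J)=M(S)$.

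Let $g\in\theta(B)\setminus G_0$, and take $i,s$ as in (d). By (a), $\eta_g(k_{is})$ is conjugate to a power of $gx_jg^{-1}$ for some $j\neq i$. Hence $k_{is}^{p_j}$ lies in $J_g=J\cap\ker\eta_g$. Its image under $\eta_1$ is conjugate to a non-trivial even permutation. Since $J_g$ is normal in $J$, Lemma 2.2 (i) gives $\eta_1(J_g)=M(S)$.

If two normal subgroups of $J$ map onto the perfect group $M(S)$, then so does their commutator, and hence their intersection. So the intersection $J^*$ of all these groups $J_g$ maps onto $M(S)$ under $\eta_1$. For $t\in G_0$ we have $\eta_t=t\eta_1t^{-1}$. Therefore $\rho(J^*)=\Delta$.

\medskip
{\em Third step: all conjugates of $\Delta$.} For a vertex $v$ put
$$\Hol(v)=\{\Omega(v,kv):k\in K\}.$$
This is a group, and $\Hol(x_0)=\rho(K)$. Moreover
$$\Hol(v')=\Omega(v,v')^{-1}\Hol(v)\,\Omega(v,v'),\qquad \Hol(\delta v)=\bar\delta\,\Hol(v)\,\bar\delta^{-1}.$$

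If $v\in Y$, then (\ref{prod}) writes $\Omega(x_0,v)$ as an element of $\Delta$ times elements commuting with $\Delta$. Hence $\Delta\subset\Hol(v)$. It follows that $g\Delta g^{-1}\subset\Hol(v)$ whenever $v\in\gamma Y$ with $\bar\gamma=g$.

Let $e$ be an edge from $v$ to $v'$. Group the factors of $\Omega(e)$ according to the cosets $gG_0$. Each non-trivial group of factors is an element of $g\Delta g^{-1}$, and in that case $v\in\gamma Y$ for some $\gamma$ with $\bar\gamma=g$. So $\Omega(e)\in\Hol(v)$, and $\Hol(v')=\Hol(v)$.

Thus $\Hol(v)$ does not depend on $v$. Consequently $\rho(K)$ contains $g\Delta g^{-1}=\Delta(gG_0g^{-1},g)$ for every $g\in G$.

\medskip
{\em Fourth step: surjectivity.} We separate the diagonal factors by the following lemma, which is proved below.

{\bf Lemma 3.1.} {\sl Let $g'=g\bar\gamma_j^{\pm1}$. A subgroup of $M(I)$ containing $\Delta(T,g)$ and $\Delta(T',g')$ also contains $\Delta(T\cap T',g)$.}

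Take a walk in the Cayley graph of $G$ for the generators $\bar\gamma_j$ which starts at $g$ and visits every element. Apply the lemma backwards along this walk. It shows that $\rho(K)$ contains $\Delta(T,g)$, where $T$ is the intersection of all conjugates of $G_0$.

This group $T$ is normal and lies in $\theta(P)$, so it is trivial. Hence $\rho(K)$ contains $M(gS)$ for every $g$. The blocks $gS$ cover $I$, and $gS$ meets $g\bar\gamma_jS$. Lemma 2.2 (ii) now gives $\rho(K)=M(I)$. \hfill QED

\medskip
Proof of Lemma 3.1. The blocks $gS$ and $g'S$ share two letters $y,y'$, in the layers $2j-1$ and $2j$. Choose $a,a'\in gS$ and $b\in g'S$ in three different layers of index greater than $2q$. Put $\alpha=(y\ a\ a')$ and $\beta=(y\ y'\ b)$.

The only layer used by both cycles is that of $y$, and $G$ acts freely on it. So $t\alpha t^{-1}$ and $t'\beta t'^{-1}$ have disjoint supports unless $t=t'$. Therefore
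$$\Big[\prod_{t\in T}t\alpha t^{-1},\ \prod_{t\in T'}t\beta t^{-1}\Big]=\prod_{t\in T\cap T'}t\,[\alpha,\beta]\,t^{-1}.$$
Here $[\alpha,\beta]=\alpha\beta\alpha^{-1}\beta^{-1}=(y\ a\ a')(y'\ a\ a')^{-1}$ is a non-trivial element of $\Alt(gS)$. Conjugate by $\Delta(T,g)$ and apply Lemma 2.2 (i). \hfill QED

\medskip
Alphabets made only of layers have size divisible by $|G|$. The next result supplies further orbits of coprime sizes.

{\bf Proposition 3.2.} {\sl Let $A^*$ be a thin set and $Q^*$ a non-empty test set. There is an epimorphism $\theta^*$ from $\Gamma$ onto a simple alternating group $G^*$ which passes $Q^*$, and there are subgroups $C_1,\dots,C_r$ of $G^*$ such that

(i) the indices $[G^*:C_i]$ have greatest common divisor $1$;

(ii) no $C_i$ contains a non-trivial element of $\theta^*(A^*)$.}

Proof. Put $\Theta=A^*\cup Q^*$. Take a frame for a connected thin subcomplex $Y_0$ containing $Z$ and $\Theta x_0$, and let $Q$ be its test set. Let $\theta:\Gamma\to G$ pass $Q\cup Q^*$. Fix distinct primes $p_1,p_2,p_3>\max(|G|,10)$, with maximum $p$.

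Apply Proposition 3.1 with $M=\Alt$ and $I=G\times\{1,\dots,m\}$, where $m$ is large and even. We get an epimorphism $\theta^*:\Gamma\to G^*=\Alt(I)$. Put $\nu=|I|=m|G|$.

By Proposition 3.1 (ii), $\theta^*(\Theta)$ has at most
$$\kappa=|G|\,(p_1+p_2+p_3)^{|G|}$$
elements. This bound does not depend on $m$.

Let $\delta\in\Theta$. Suppose first that $\bar\delta\neq1$. A letter $(g,l)$ with $l>2q$ lies in the block $gS$ and in no other, while $\theta^*(\delta)$ sends it into $\bar\delta gS$. So all these letters are moved. Suppose next that $\bar\delta=1$ and $\theta^*(\delta)\neq1$. Then some $y_g$ is non-trivial, and it moves at least $m/p$ letters.

Thus, for large $m$, every non-trivial element of $\theta^*(\Theta)$ moves at least $c\nu$ letters, where $c=1/(p|G|)$. The first case also shows that $1\notin\theta^*(Q^*)$. As $Q^*P=Q^*$ is non-empty, $\theta^*(P)$ is a proper subgroup of the simple group $G^*$. So $\theta^*$ passes $Q^*$.

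A permutation $\pi$ moving at least $c\nu$ letters admits $s\geq c\nu/3$ disjoint pairs $\{y,\pi y\}$. A $\pi$-invariant set splits none of these pairs. Choose a $k$-element subset of $I$ uniformly at random, where $k_0\leq k\leq\nu-k_0$.

The probability that it contains none of the $2s$ paired letters, or all of them, is at most $2(1-2c/3)^{k_0}$. Given that it contains exactly $j$ of them, with $0<j<2s$, the probability that it splits no pair is zero for odd $j$. For even $j$ this probability is
$$\binom{s}{j/2}\Big/\binom{2s}{j}\ \leq\ \frac1s.$$

Fix $k_0$ with $2\kappa(1-2c/3)^{k_0}<1/2$, and then take $m$ large. For every $k$ with $k_0\leq k\leq\nu-k_0$, some $k$-element subset is then preserved by no non-trivial element of $\theta^*(\Theta)$. We take the stabilizers of these subsets as the $C_i$. They satisfy (ii), and their indices are the numbers $\binom\nu k$.

Prime powers have density zero. We can therefore choose $m$ so that $\nu>k_0^2$ and none of $\nu,\nu-1,\dots,\nu-k_0+1$ is a prime power.

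Let $\lambda\leq\nu$ be a prime, and let $k$ be its largest power not exceeding $\nu$. Then $k>\sqrt\nu>k_0$ and $k\leq\nu-k_0$. By Lucas' theorem, $\binom\nu k$ is congruent modulo $\lambda$ to the leading digit of $\nu$ in base $\lambda$, which is non-zero. Primes larger than $\nu$ divide none of the indices. This proves (i). \hfill QED

\medskip
Proof of Theorem 1.1. Take a frame for $Y_0=Z$, with its sets $A$ and $Q$.

By Lemma 2.1 (ii) and (F3), the conjugates of $P$ have trivial intersection. So each of the finitely many conjugacy classes of non-trivial torsion elements has a representative $t\notin P$. Let $Q^*$ be the union of $Q$ and the test sets $tP$.

Apply Proposition 3.2 to $A$ and $Q^*$. It gives $\theta^*:\Gamma\to G^*$, with torsion-free kernel, and subgroups $C_1,\dots,C_r$. Since their indices are coprime, every sufficiently large $n$ can be written as
$$n=m|G^*|+\sum_{i=1}^r n_i\,[G^*:C_i],\qquad 0\leq n_i<|G^*|,$$
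and $m$ tends to infinity with $n$.

Let $I$ consist of $m$ layers and of $n_i$ copies of $G^*/C_i$ for each $i$, with the trivial cosets as marked points. The group $G^*$ is perfect, so it acts by even permutations. Thus $I$ is an alphabet with $n$ letters for $\theta^*$.

Fix three distinct primes larger than $|G^*|$. For large $n$, Lemma 2.2 (iii) provides generators of these orders for the special automorphism group of the block. Proposition 3.1 then gives an epimorphism $\rho:\Gamma\to\SAut(F_n)$.

By Proposition 3.1 (i), a torsion element $\delta\neq1$ is sent to a conjugate of $\theta^*(\delta)\neq1$. Hence the kernel of $\rho$ is torsion-free. \hfill QED

\begin{thebibliography}{GMRS}

\bibitem[A]{A} I.~Agol, {\em The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves and J.~Manning, Doc. Math. 18 (2013), 1045--1087.

\bibitem[BH]{BH} M.~Bridson, A.~Haefliger, {\em Metric Spaces of Non-Positive Curvature}, Springer, 1999.

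\bibitem[BT]{BT} G.~Baumslag, T.~Taylor, {\em The centre of groups with one defining relator}, Math. Ann. 175 (1968), 315--319.

\bibitem[BW]{BW} N.~Bergeron, D.~Wise, {\em A boundary criterion for cubulation}, Amer. J. Math. 134 (2012), 843--859.

\bibitem[C]{C} M.~Conder, {\em Generators for alternating and symmetric groups}, J. London Math. Soc. 22 (1980), 75--86.

\bibitem[CW]{CW} J.~Crisp, B.~Wiest, {\em Embeddings of graph braid and surface groups in right-angled Artin groups and braid groups}, Algebr. Geom. Topol. 4 (2004), 439--472.

\bibitem[E]{E} B.~Everitt, {\em Alternating quotients of Fuchsian groups}, J. Algebra 223 (2000), 457--476.

\bibitem[G]{G} S.~Gersten, {\em A presentation for the special automorphism group of a free group}, J. Pure Appl. Algebra 33 (1984), 269--279.

\bibitem[GMRS]{GMRS} R.~Gitik, M.~Mitra, E.~Rips, M.~Sageev, {\em Widths of subgroups}, Trans. Amer. Math. Soc. 350 (1998), 321--329.

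\bibitem[H]{H} F.~Haglund, {\em Isometries of CAT(0) cube complexes are semi-simple}, Ann. Math. Qu\'ebec 47 (2023), 249--261.

\bibitem[HW]{HW} F.~Haglund, D.~Wise, {\em Special cube complexes}, Geom. Funct. Anal. 17 (2008), 1551--1620.

\bibitem[L]{L} J.~Lanier, {\em Generating mapping class groups with elements of fixed finite order}, J. Algebra 511 (2018), 455--470.

\bibitem[LS]{LS} M.~Liebeck, A.~Shalev, {\em Fuchsian groups, coverings of Riemann surfaces, subgroup growth, random quotients and random walks}, J. Algebra 276 (2004), 552--601.

\bibitem[LTW]{LTW} A.~Lucchini, M.C.~Tamburini, J.S.~Wilson, {\em Hurwitz groups of large rank}, J. London Math. Soc. 61 (2000), 81--92.

\bibitem[M1]{M1} A.~Minasyan, {\em On products of quasiconvex subgroups in hyperbolic groups}, Internat. J. Algebra Comput. 14 (2004), 173--195.

\bibitem[M2]{M2} A.~Minasyan, {\em Separable subsets of GFERF negatively curved groups}, J. Algebra 304 (2006), 1090--1100.

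\bibitem[NR]{NR} G.~Niblo, L.~Reeves, {\em Coxeter groups act on CAT(0) cube complexes}, J. Group Theory 6 (2003), 399--413.

\bibitem[TW]{TW} M.C.~Tamburini, J.S.~Wilson, {\em On the $(2,3)$-generation of automorphism groups of free groups}, Bull. London Math. Soc. 29 (1997), 43--48.

\end{thebibliography}
\end{document}
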